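\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{letterthm}{Theorem}
\newtheorem{lettercor}[letterthm]{Corollary}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\univ}[1]{\widetilde{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Tarski monsters of type $FP_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an infinite, torsion-free group of type $FP_2$ in which every proper subgroup is cyclic. In particular, an almost finitely presented group whose subgroups of infinite index are all free need not be free or a surface group. This gives a negative answer to the homological form of a question of Wilton. The proof makes the relators of a small-cancellation construction homologically redundant, by killing surfaces drawn from a right-angled building.
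\end{abstract}

In a free group, and in the fundamental group of a closed aspherical surface, every subgroup of infinite index is free. Wilton proved that there are no other infinite examples among cubulated hyperbolic groups or among one-relator groups, and he asked how far this extends \cite{Wilton}.

\begin{question}[Wilton]\label{qu:W}
Are free groups and surface groups the only infinite, finitely presented groups in which all subgroups of infinite index are free?
\end{question}

Some finiteness hypothesis is needed, because Ol'shanskii constructed torsion-free \emph{Tarski monsters}: non-abelian, torsion-free groups whose proper subgroups are all cyclic \cite{Ol79}. Such a group is generated by two elements, and the known examples are infinitely presented.

Between finite generation and finite presentability lies the class of groups of type $FP_2$, also called \emph{almost finitely presented}. These are the quotients of finitely presented groups by perfect normal subgroups. For the theorems that recognise free and surface groups, this homological hypothesis is usually enough. Dunwoody's accessibility theorem \cite{Dunwoody} and Bowditch's characterisation of surface groups \cite{BowPlanar} both hold at this level of generality. Wilton also presents his theorem as a converse to a purely homological theorem of Strebel \cite{Strebel}. One might therefore hope to settle Question \ref{qu:W} by homological methods, for all groups of type $FP_2$. Our main theorem shows that this is impossible.

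\begin{letterthm}\label{thm:A}
There is an infinite, torsion-free group of type $FP_2$ that is not cyclic, but in which every proper subgroup is cyclic. In particular, Question \ref{qu:W} has a negative answer for almost finitely presented groups.
\end{letterthm}

The construction can start from any non-elementary, torsion-free hyperbolic group.

\begin{letterthm}\label{thm:B}
Let $\Gamma$ be a non-elementary, torsion-free hyperbolic group and $S\subseteq\Gamma$ a finite set. There is an epimorphism $\Gamma\to G$, injective on $S$, such that:
\begin{enumerate}[(i)]
\item $G$ is non-abelian, torsion-free and simple, and every proper subgroup of $G$ is cyclic;
\item $G$ is the quotient of a torsion-free hyperbolic group by a perfect normal subgroup, and so has type $FP_2$.
\end{enumerate}
\end{letterthm}

\noindent Theorem \ref{thm:A} is an immediate consequence. Taking $\Gamma$ to be a cocompact lattice in $Sp(2,1)$ gives the following.

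\begin{lettercor}
There is a torsion-free Tarski monster of type $FP_2$ with Kazhdan's property (T).
\end{lettercor}

\begin{remark}
The group $G$ is a direct limit of non-elementary hyperbolic groups and is not itself hyperbolic, so it is not finitely presented. Question \ref{qu:W} as stated remains open, as does its special case for hyperbolic groups, which is due to Gromov and Whyte. Theorem \ref{thm:A} shows that a positive answer to Question \ref{qu:W} would have to distinguish simple connectivity from the vanishing of first homology.
\end{remark}

To our knowledge, no Tarski monster was previously known to have type $FP_2$. Infinitely presented groups of type $FP_2$ were first found by Bestvina--Brady \cite{BB}, and Leary \cite{Leary} and Brown--Leary \cite{BL} constructed uncountable families of them. In those examples the homologically redundant relators belong to a prescribed family, whereas building a monster requires relators inside every non-cyclic subgroup. Fournier-Facio and Sun have shown how to control the cohomological dimension of monsters \cite{FFS}. Infinite, finitely presented periodic groups have recently been constructed \cite{OAI}, but groups with torsion have no bearing on Question \ref{qu:W}.

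As in Ol'shanskii's work \cite{Ol93}, the group $G$ is the limit of a sequence of small-cancellation quotients, which force each non-commuting pair in turn to generate. The relators in such a construction are normally homologically independent. We add further relators whose purpose is to make the earlier ones redundant, and leave these to be dealt with at later stages.

The mechanism is as follows. Suppose that $u$ is a relator, $x$ is a generator, and $[u,x]$ is the boundary of a surface. If we kill the fundamental group of the surface, then $[u,x]$ becomes a product of commutators of relators, so $x$ fixes the class of $u$ in the relation module. Doing this for all $u$ and $x$ reduces the problem to controlling $H_2(G;\Z)$, which can be killed by a form of relative hyperbolisation \cite{DJW}.

The difficulty is that the surface must satisfy a small-cancellation condition, for a relator $u$ that is not known in advance. We find such surfaces in a Bourdon building \cite{Bourdon}. A lattice $M$ in the building is mapped onto the current group so that paths along certain walls spell out every element, while geodesics transverse to those walls are undistorted. We then take a congruence surface, of logarithmic girth as in Margulis's construction \cite{Margulis}, cut it along a wall, write $u$ along the cut, and colour the rest at random, in the spirit of Gromov's randomly labelled graphs \cite{GroRandom}. Each map from $M$ is used only once. Before it is used a new one is installed, and the old map makes the relators of its successor redundant.

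Section \ref{sec:prelim} collects what we need about quotients and overgroups of hyperbolic groups. Section \ref{sec:building} introduces the building and the maps from $M$. The coloured surfaces are constructed in Section \ref{sec:surfaces} and killed in Section \ref{sec:tubes}. Theorem \ref{thm:B} is proved in Section \ref{sec:monsters}, and Section \ref{sec:questions} poses some questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Overlaps}

All hyperbolic groups in this paper are torsion-free, so the centraliser of a non-trivial element is cyclic. A \emph{model} for a hyperbolic group $\Gamma$ is a proper geodesic space $Z$ on which $\Gamma$ acts properly and cocompactly by isometries. We write $\delta>0$ for a hyperbolicity constant.

The \emph{hull} of a subset of $Z$ is the union of the geodesics joining its points. The \emph{overlap} of two geodesics or hulls is the diameter of the intersection of their $20\delta$-neighbourhoods. Enlarging this radius changes overlaps by a bounded amount. Quasigeodesics are straightened to geodesics before overlaps are measured.

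Two $\Gamma$-invariant families of uniform quasigeodesics are \emph{independent} if the overlaps between members of one and members of the other are bounded. In this context, an element $g\neq1$ stands for the family of axes of its conjugates. Two paths are \emph{$r$-parallel} if their initial points are at distance at most $r$, and so are their terminal points.

A homomorphism $\pi$ \emph{preserves} an element $g$ if $\pi(g)\neq1$ and $\pi$ maps the centraliser of $g$ onto the centraliser of $\pi(g)$.

\subsection{Small cancellation}

Let $K_1,\ldots,K_m$ be non-trivial subgroups of $\Gamma$, and for each $j$ let $H_j\subseteq Z$ be a hull on which $K_j$ acts cocompactly. Let $T$ be the least translation length of a non-trivial element of any $K_j$. Let $\Delta$ be the supremum of the overlaps of $H_i$ with $\gamma H_j$, taken over all $i,j$ and $\gamma\in\Gamma$ such that $i\neq j$ or $\gamma\notin K_j$. Let $N$ be the normal closure of the $K_j$, and write $\bar\Gamma=\Gamma/N$.

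The cone-off $\dot Z$ is obtained by attaching a hyperbolic cone of radius $\rho$ to a small neighbourhood of each translate of each $H_j$. Distances in $\dot Z$ between points of $Z$ are computed using chains of steps, each of which lies in $Z$ or crosses one cone. A step of length $\mu<2\rho$ across a cone joins points at distance at most $\pi\sinh(\mu/2)$ in $Z$. We use the following theorem of Delzant--Gromov \cite{DG}, in the form given by Coulon \cite[\S\S5--6]{Coulon}. See also \cite[\S5]{DGO}.

\begin{theorem}\label{thm:sc}
There are absolute constants $\delta_0,\delta_1,\Delta_0,\rho_0>0$ with the following property. Suppose that $\rho\geq\rho_0$, $\delta\leq\delta_0$, $\Delta\leq\Delta_0$ and $T\geq\pi\sinh\rho$. Then $\bar\Gamma$ is torsion-free, and $\bar Z=N\backslash\dot Z$ is a $\delta_1$-hyperbolic model for $\bar\Gamma$. For each $z\in Z$, the ball of radius $\rho/20$ about $z$ in $\dot Z$ maps isometrically onto a ball in $\bar Z$, and every non-trivial element of $N$ moves $z$ by at least $\rho/5$ in $\dot Z$.
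\end{theorem}

It is essential for us that the constant $\Lambda$ in the next result does not depend on the group.

\begin{proposition}\label{prop:sc}
There are absolute constants $0<\epsilon<1\leq\Lambda$ such that, if $\delta,\Delta\leq\epsilon T$, then $\bar\Gamma$ is torsion-free and hyperbolic, with a model $\bar Z$ that receives an equivariant $1$-Lipschitz map $z\mapsto\bar z$ from $Z$. Call a geodesic of $Z$ \emph{admissible} if its overlap with every $\gamma H_j$ is at most $2\epsilon T$. Then the following also hold.
\begin{enumerate}[(i)]
\item There is $c$ such that $d(\bar x,\bar y)\geq d(x,y)/\Lambda-c$ whenever $[x,y]$ is admissible.
\item For every $r$ there is $r'$ with the following property. If $\sigma,\sigma'$ are admissible, $|\sigma|\geq r'$, and $\bar\sigma$ is $r$-parallel to $\bar\gamma\bar\sigma'$, then $\bar\gamma$ has a preimage $\gamma\in\Gamma$ such that $\sigma$ is $r'$-parallel to $\gamma\sigma'$.
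\end{enumerate}
In particular, independent families of admissible geodesics have independent images.
\end{proposition}

\begin{proof}
Fix $\rho\geq\rho_0$, large compared with $\delta_1$, and rescale so that $T=\pi\sinh\rho$. Choose $\epsilon$ so that $\epsilon T\leq\min(\delta_0,\Delta_0,10^{-3})$. Then Theorem \ref{thm:sc} applies.

Let $\sigma$ be admissible. Nearest-point projection to $\sigma$ increases distances by at most $1$, and sends the base of each cone to a set of diameter at most $1$. Consider a chain of length $D$ in $\dot Z$ between two points of $\sigma$. It has at most $D$ cone steps of length greater than $1$, and each moves the projection by at most $1$. These steps cut the chain into at most $D+1$ stretches. Since $\pi\sinh(\mu/2)\leq2\mu$ for $\mu\leq1$, each stretch moves the projection by at most twice its length plus $1$. So the two points are at distance at most $4D+1$ in $Z$.

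Thus $\sigma$ is a $(4,1)$-quasigeodesic in $\dot Z$, and $\bar\sigma$ is a $\rho/20$-local $(4,1)$-quasigeodesic in $\bar Z$. As $\rho$ is large, $\bar\sigma$ is a global quasigeodesic with absolute constants. This proves (i).

In (ii), the paths $\bar\sigma$ and $\bar\gamma\bar\sigma'$ fellow-travel at an absolute distance, apart from end segments whose lengths are bounded in terms of $r$. Take points $x_0,\ldots,x_n$ at unit spacing along the middle part of $\sigma$, and corresponding points $x'_j$ on $\sigma'$. Each $j$ gives a preimage $\gamma_j$ of $\bar\gamma$ such that $x_j$ and $\gamma_jx'_j$ are at absolutely bounded distance in $\dot Z$. Then $\gamma_{j+1}\gamma_j^{-1}\in N$ moves $\gamma_jx_j'$ by less than $\rho/5$, so all the $\gamma_j$ equal a single element $\gamma$. By the estimate for cone steps, $x_j$ and $\gamma x'_j$ are also at bounded distance in $Z$, and (ii) follows.
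\end{proof}

\begin{lemma}\label{lem:short}
Fix $Z$ and $g\neq1$. If $T$ is sufficiently large in Proposition \ref{prop:sc}, then the axes of conjugates of $g$ are admissible, and $\Gamma\to\bar\Gamma$ preserves $g$.
\end{lemma}

\begin{proof}
Suppose that an axis of $g$ overlaps $\gamma H_j$ by more than $2\epsilon T$. For large $T$, the overlap of $\gamma H_j$ with $g\gamma H_j$ then exceeds $\Delta$. So $g$ is conjugate into $K_j$, which is impossible once $T$ exceeds its translation length. Hence the axes are admissible, and $\bar g\neq1$ by (i).

If $\bar\gamma$ commutes with $\bar g$, then there is $r$ such that $\bar\sigma$ and $\bar\gamma\bar\sigma$ are $r$-parallel for all segments $\sigma$ of an axis. Apply (ii) with $\sigma$ very long. Since translates of the axis with distinct endpoints have bounded overlap, the resulting preimage $\gamma$ commutes with $g$.
\end{proof}

The next lemma is a version of Ol'shanskii's standard supply of relators \cite{Ol93}.

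\begin{lemma}\label{lem:absorb}
Suppose that none of $h,y_1,\ldots,y_m\in\Gamma$ commutes with $f$. Set $e(j,i)=jn^2+in$ and
\[
r_j=y_jf^{e(j,1)}hf^{e(j,2)}\cdots hf^{e(j,n)}\,.
\]
As $n\to\infty$, the subgroups $\langle r_j\rangle$ have hulls for which $T\asymp n^3$ and $\Delta=O(n^2)$. Any family that is independent of $f$ has overlaps with these hulls that are bounded independently of $n$.
\end{lemma}

\begin{proof}
The powers of $r_j$ spell a broken path, made of long segments of translates of the axis of $f$ joined by bounded connectors. Consecutive segments lie on distinct translates, so backtracking is bounded. Hence the path is a uniform quasigeodesic, and we take its hull. The estimate for $T$ and the last assertion follow.

An overlap of length greater than a large multiple of $n^2$ contains two consecutive segments in its interior. Each must run along a segment of the other path, on the same translate of the axis, with the same length up to $O(1)$. The exponents differ pairwise by at least $n$, so corresponding segments have the same exponent. After multiplying by a power of $r_j$, the element giving the overlap therefore stabilises two distinct translates of the axis, and so is trivial.
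\end{proof}

\subsection{Overgroups}

We kill second homology by combining the reflection trick with relative hyperbolisation, as in \cite{DJW}.

\begin{lemma}\label{lem:H2}
Every torsion-free hyperbolic group $\Gamma$ is a malnormal, quasiconvex subgroup of a torsion-free hyperbolic group $\Gamma^+$ such that $H_2(\Gamma;\Z)\to H_2(\Gamma^+;\Z)$ is zero.
\end{lemma}

\begin{proof}
By \cite[Proposition 2.1]{Dran}, there is a finite flag simplicial $2$-complex $L$ without induced squares such that $\pi_1L=\Gamma$. Let $R$ be the union of those faces of the cube $[-1,1]^{L^{(0)}}$ whose set of free coordinates is empty or spans a simplex of $L$. Every vertex link of $R$ is $L$. Remove a small open ball about one vertex $o$ to obtain $R^\circ$, and let $\Gamma^+=\pi_1R^\circ$.

Given a $2$-cycle $z$ in $L$, replace each simplex by the product chain with factor $[-1,1]$ in the coordinates of that simplex and factor $\partial[-1,1]$ in all the others. The result is a $3$-cycle in $R$ whose local class at $o$ is $\pm z$. So $z$ bounds in $R^\circ$. Since $H_2(L)\to H_2(\Gamma)$ is onto, the assertion about homology follows.

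The group $\Gamma^+$ is the fundamental group of a complex of groups over $R$, with local group $\Gamma$ at $o$ and trivial local groups elsewhere. The links in the local developments are $L$ and its universal cover, which are flag and have no induced squares. So this complex of groups is negatively curved \cite[\S4.2]{GroHyp}, and therefore develops to a CAT($-1$) cube complex \cite[Theorem III.$\mathcal C$.4.17]{BH}.

The action of $\Gamma^+$ on the development is cocompact, edge stabilisers are trivial, and non-trivial vertex stabilisers are conjugates of $\Gamma$. Finite subgroups have fixed points, so $\Gamma^+$ is torsion-free. Each edge lies in finitely many squares, so the $1$-skeleton is a fine hyperbolic graph, and $\Gamma^+$ is hyperbolic relative to $\Gamma$ \cite{BowRel}. Since $\Gamma$ is hyperbolic, so is $\Gamma^+$, and $\Gamma$ is malnormal and quasiconvex \cite{Osin}.
\end{proof}

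\begin{lemma}\label{lem:model}
Let $\Gamma$ be malnormal and quasiconvex in a hyperbolic group $\Gamma^+$. Every model $Z$ for $\Gamma$ embeds equivariantly and isometrically in a model for $\Gamma^+$, in which distinct translates of $Z$ have bounded overlap.
\end{lemma}

\begin{proof}
Take one copy of $Z$ for each coset of $\Gamma$, and join the copies equivariantly by edges corresponding to a finite generating set of $\Gamma^+$. By malnormality and quasiconvexity, nearest-point projection to $Z$ sends every edge, and every other copy of $Z$, to a set whose diameter in $Z$ is at most some constant $D$. Now give the edges length $2D$. An excursion from $Z$ that uses $n$ edges moves the projection by at most $(2n-1)D$, so it is not a shortcut.
\end{proof}

\section{A right-angled building}\label{sec:building}

\subsection{Colours and transverse geodesics}

Fix an integer $q$. Its value, an absolute constant, is chosen at the end of Section \ref{sec:surfaces}. The \emph{types} are $1,\ldots,5$, read modulo $5$. For each type $i$, let $Q_i$ be a finite set of \emph{colours}, each of which is declared even or odd. Every $Q_i$ contains $q$ \emph{ordinary} colours of each parity. The only other colours are the following \emph{special} ones:
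\[
a\ \text{(even)},\ a_0,a_1\ \text{(odd)}\ \text{in }Q_2\,;\qquad c_0\ \text{(even)},\ c_1\ \text{(odd)}\ \text{in }Q_5\,.
\]

Identify each $Q_i$ with a cyclic group, and form the graph product in which $Q_i$ commutes with $Q_{i\pm1}$. Let $X$ be its Cayley graph with respect to all non-trivial elements of the $Q_i$. This is the chamber graph of a Bourdon building \cite{Bourdon}. Mapping to $\prod_iQ_i$ gives each vertex one colour of each type, and an edge of type $i$ changes only the $i$-colour.

Let $M$ be the kernel of this map. It is torsion-free and hyperbolic \cite{Meier}, and $X$ is a model for it. Let $B$ be the finite complex obtained from $M\backslash X$ by filling in the defining triangles and squares, so that $\pi_1B=M$.

The geodesics of $X$ are the paths labelled by reduced words. Two geodesics with the same endpoints are \emph{shuffles} of each other, meaning that they differ by exchanging consecutive letters of commuting types \cite{Green}.

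\begin{lemma}\label{lem:factor}
Let $\sigma,\sigma'$ be $r$-parallel geodesics in $X$ with $|\sigma|\geq2r+3$. After shuffling, they contain subpaths with the same label $c$, where $|c|\geq|\sigma|-2r$. The initial vertices of these subpaths are either equal or joined by an edge. In the second case, if the edge has type $i$, then $c$ involves only the types $i\pm1$.
\end{lemma}

\begin{proof}
Let $g$ and $g'=h_1gh_2$ be the labels, where $|h_1|,|h_2|\leq r$. Multiplying by one letter at a time gives reduced factorisations
\[
g=g_1c_1\,,\qquad h_1g=g_1'c_1=c_2g_2\,,\qquad g'=c_2g_2'
\]
with $|g_1|,|g_2|\leq r$. The two factorisations of $h_1g$ are shuffles of each other, so $g_1'=\alpha\beta$, $c_1=cd$, $c_2=\alpha c$ and $g_2=\beta d$, where every letter of $\beta$ commutes past every letter of $c$. Thus $c$ occurs in both $g$ and $g'$, at vertices that differ by $\beta$. As $|c|\geq3$, it involves two non-commuting types, and only one type commutes with both.
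\end{proof}

\begin{definition}
A \emph{corner} is a path consisting of an edge of type $2$ and an edge of type $5$, in either order. It is \emph{special} if the $2$-colours and $5$-colours of all its vertices are special. A geodesic in $X$ is \emph{transverse} if none of its shuffles contains a special corner.
\end{definition}

Subpaths and $M$-translates of transverse geodesics are transverse.

Let $\mathcal B$ be the set of vertices of $B$ with $2$-colour $a$ and a special $5$-colour. For $b\in\mathcal B$ and $x\in\{0,1\}$, let $x^b$ be the loop at $b$ of type $2525$ in which the $2$-colour changes to $a_x$ and back, and the $5$-colour changes to the other special colour and back. Concatenation defines a loop $w^b$ for every binary word $w$. Its lifts are geodesics in which every corner is special, so by Lemma \ref{lem:factor} they have bounded overlaps with transverse geodesics.

\subsection{Maps from the lattice}

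Let $\phi:M\to\Gamma$ be a homomorphism to a hyperbolic group with a model $Z$, and let $\iota$ be a $\phi$-equivariant map from the vertices of $X$ to $Z$. The first property below says that $\Gamma$ has the same transverse geometry as $M$.

\begin{definition}
The map $\phi$ is \emph{$\lambda$-faithful} if the following hold.
\begin{enumerate}[(F1)]
\item There are $s,c>0$ such that, for every transverse geodesic $\sigma$, the distance between the endpoints of $\iota\sigma$ lies between $s|\sigma|/\lambda-c$ and $s|\sigma|+c$.
\item For every $r$ there is $r'$ with the following property. If $\sigma,\sigma'$ are transverse, $|\sigma|\geq r'$, and $\iota\sigma$ is $r$-parallel to $\gamma\iota\sigma'$, then $\gamma=\phi(m)$ for some $m\in M$ such that $\sigma$ is $r'$-parallel to $m\sigma'$.
\end{enumerate}
When we speak of independence or admissibility, $\phi$ stands for the family of quasigeodesics $\gamma\iota\sigma$ with $\gamma\in\Gamma$ and $\sigma$ transverse.
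\end{definition}

Faithfulness, with the same $\lambda$, and independence both persist on passing to the model of Lemma \ref{lem:model}. In Proposition \ref{prop:sc}, if $\phi$ is $\lambda$-faithful and admissible, then its composition with $\Gamma\to\bar\Gamma$ is $\Lambda\lambda$-faithful.

The second property says that the loops $w^b$ can spell anything.

\begin{definition}
The map $\phi$ is \emph{spanning} if there are a finite set $\mathcal W$ of binary words, elements $x_w\in\Gamma$ for $w\in\mathcal W$, and paths $\eta_b$ from the base point of $B$ to each $b\in\mathcal B$, such that:
\begin{enumerate}[(i)]
\item $\phi(\eta_bw^b\eta_b^{-1})=x_w$ for all $w\in\mathcal W$ and $b\in\mathcal B$;
\item the $x_w$ generate $\Gamma$ as a monoid;
\item $\mathcal W$ contains two words of coprime lengths for which $x_w=1$.
\end{enumerate}
\end{definition}

We can always install a new map with both properties, while keeping an old one alive.

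\begin{proposition}\label{prop:install}
Let $\Gamma$ be a torsion-free hyperbolic group, let $f,h\in\Gamma$ be non-commuting elements, and let $F\subseteq\Gamma\smallsetminus1$ be finite. There are an epimorphism $\pi:\Gamma\to\bar\Gamma$ to a torsion-free hyperbolic group and a map $\psi:M\to\bar\Gamma$ such that:
\begin{enumerate}[(i)]
\item $\pi(f)$ and $\pi(h)$ generate $\bar\Gamma$, and $\pi$ induces the zero map on $H_2(-;\Z)$;
\item $\pi$ preserves every element of $F$;
\item $\psi$ is spanning, $\Lambda$-faithful, and independent of every element of $\pi(F)$.
\end{enumerate}
If we are also given a $\lambda$-faithful map $\phi:M\to\Gamma$ that is independent of $f$, then we may arrange that:
\begin{enumerate}[(i)]
\setcounter{enumi}{3}
\item $\pi\phi$ is $\Lambda\lambda$-faithful, for the same model of $\bar\Gamma$, and independent of $\psi$.
\end{enumerate}
\end{proposition}

\begin{proof}
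Let $\Gamma^*=\Gamma^+*M$, with $\Gamma^+$ as in Lemma \ref{lem:H2}. As a model, take the tree of spaces made from $X$ and the model of Lemma \ref{lem:model}. The inclusion $\psi$ of the factor $M$ is $1$-faithful, and is independent of $\phi$ and of each non-trivial element of $\Gamma$. Centralisers of such elements are the same in $\Gamma^*$ as in $\Gamma$. We impose two families of relators, depending on a large integer $n$.

First, choose generators $y_j$ of $\Gamma^*$. Multiplying by $h$ where necessary, we obtain elements that do not commute with $f$ and that still generate $\Gamma^*$ together with $h$. Impose the relators $r_j$ of Lemma \ref{lem:absorb}.

Second, choose a set $\mathcal W$ of binary words, with one word for each element $x_w$ of a finite symmetric generating set of $\Gamma$, and two further words with $x_w=1$. Let one of the last two have length $n^3+1$, and let all the others have length $n^3$. By choosing the letters at random, we can ensure that no word of length $\lceil30\log_2n\rceil$ occurs twice among these words and their reverses. Fix one $1$-colour. For each $b\in\mathcal B$ with that $1$-colour, choose $\eta_b$ and impose the relators
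\[
x_w^{-1}\,\eta_bw^b\eta_b^{-1}\qquad(w\in\mathcal W)\,.
\]
For the other $b\in\mathcal B$, define $\eta_b$ by appending an edge of type $1$. The required relations then hold for them too, since type $1$ commutes with types $2$ and $5$.

A relator in the second family has a quasi-axis made of lifts of $w^b$ and bounded connectors. By Lemma \ref{lem:factor}, a long overlap between two such lifts gives a common subword of the corresponding binary words or their reverses. If the overlap exceeds a large multiple of $\log n$, it therefore matches the same word, in the same position and direction. The colours then show that the two vertices $b$ agree, and the element giving the overlap is a power of the relator.

Overlaps between the two families are bounded, since their long segments lie in different free factors. So $T\asymp n^3$ and $\Delta=O(n^2)$, and Proposition \ref{prop:sc} applies for large $n$. Both $\phi$ and $\psi$ have bounded overlaps with all the relators, and so are admissible. Lemma \ref{lem:short} applies to $F$. This gives (ii)--(iv). Finally, the relators $r_j$ ensure that $f$ and $h$ generate the quotient, and $\pi$ factors through $\Gamma^+$, which gives (i).
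\end{proof}

\section{Coloured surfaces}\label{sec:surfaces}

\subsection{Congruence surfaces}

Let $W=\langle s_1,\ldots,s_5\mid s_i^2,[s_i,s_{i+1}]\rangle$ be the reflection group of a right-angled pentagon. Let $V=\Z^5$, with basis $\alpha_i$ and the symmetric form
\[
\ip{\alpha_i}{\alpha_i}=1\,,\qquad\ip{\alpha_i}{\alpha_{i\pm1}}=0\,,\qquad\ip{\alpha_i}{\alpha_{i\pm2}}=-1\,.
\]
The form has determinant $-1$, and the dual basis $\omega_i$ satisfies $\alpha_i=\omega_i-\omega_{i+2}-\omega_{i-2}$. In the Tits representation, $s_i$ acts as the reflection in $\alpha_i$. It fixes $\omega_j$ for $j\neq i$, and
\begin{equation}\label{eq:rec}
s_i\omega_i=\omega_i-2\alpha_i=-\omega_i+2\omega_{i+2}+2\omega_{i-2}\,.
\end{equation}
The representation is faithful, and the stabiliser of $\omega_i$ is $\langle s_j\mid j\neq i\rangle$ \cite[Appendix D]{Davis}.

Let $p$ be a large prime, and put $\ell=\lfloor\frac12\log p\rfloor$. Let $A$ be the image of $W$ in $O(V/pV)\times(\Z/2)^5$, where the second factor is the abelianisation. So each $g\in A$ has a \emph{matrix} and five \emph{parities}.

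Let $\Sigma$ be the Cayley graph of $A$, with a square attached for each commuting pair of generators at each vertex. It is a quotient of the Davis complex by a subgroup of $[W,W]$, and so is a closed orientable surface. An edge path in $\Sigma$ is \emph{reduced} if its label is a reduced word in $W$.

The \emph{$i$-region} of a vertex $g$ is the triple consisting of $i$, the vector $g\omega_i\in V/pV$, and the $i$th parity of $g$. It changes exactly along edges of type $i$. A $2$-region or $5$-region is \emph{special} if its vector lies in the $\langle s_2,s_5\rangle$-orbit of $\omega_2$ or $\omega_5$ respectively, and all other regions are \emph{ordinary}. Induction shows that the special vectors of types $2$ and $5$ are
\begin{align*}
v_j&=(s_2s_5)^j\omega_2=\omega_2-2j^2\alpha_2-2j(j-1)\alpha_5\,,\\
v'_j&=(s_5s_2)^j\omega_5=\omega_5-2j^2\alpha_5-2j(j-1)\alpha_2\,,
\end{align*}
for $j\in\Z/p$. They lie on two parabolas, which gives the following fact.
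\begin{equation}\label{eq:chord}
\text{A non-zero difference $v_i-v_j$ determines $i$ and $j$, and likewise for $v'$.}
\end{equation}

Let $D=\langle s_1,s_2,s_5\rangle$. Consider the vertices whose matrix lies in the image of $D$, together with the edges of types $1$, $2$ and $5$ between them. We call the components of this graph the \emph{walls} of $\Sigma$. Since $s_2s_5$ is unipotent, it has order $2p$ in $A$. So each wall consists of two cycles of length $4p$, joined by edges of type $1$.

\begin{lemma}\label{lem:girth}
The following hold for large $p$.
\begin{enumerate}[(i)]
\item A non-empty reduced path of length at most $\ell$ is not closed, and the successive $i$-regions that it meets have distinct vectors.
\item A reduced path of length at most $\ell$ with both endpoints in walls is contained in a wall.
\item A corner whose $2$-regions and $5$-regions are all special is contained in a wall.
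\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:rec}, an element of $W$ of length at most $\ell$ has matrix entries at most $5^\ell<p/2$ in absolute value. So if it fixes $\omega_i$ modulo $p$, then it fixes $\omega_i$. This proves (i). In (ii), the label fixes $\omega_3$ and $\omega_4$ modulo $p$, and hence lies in $D$.

For (iii), let $g$ be the middle vertex. The difference $g\omega_2-gs_2\omega_2=2g\alpha_2$ has norm $4$, while $v_i-v_j$ has norm $4(i-j)^2$. So these two special vectors are consecutive. After multiplying $g$ on the left by an element of $\langle s_2,s_5\rangle$, we may assume that $g$ fixes $v_0$ and $v_1$, and hence $\alpha_2$. Since $\ip{v'_j}{\alpha_2}=2j$, it also fixes $v'_0$ and $v'_1$. These four vectors span $\alpha_1^\perp$, so the matrix of $g$ is $1$ or $s_1$.
\end{proof}

As in $X$, a reduced path in $\Sigma$ is \emph{transverse} if no shuffle of it contains a corner of the kind described in (iii).

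\subsection{Rigidity of transverse paths}

The special regions will not be coloured at random. The next lemma shows that enough ordinary regions remain to tell any two transverse paths apart.

\begin{lemma}\label{lem:window}
There is an absolute constant $L$ such that the following holds for large $p$. Let $\tau\in SO(V/pV)$ be non-trivial. Every transverse path of length $L$ enters a region whose vector $v$ satisfies $\tau v\neq v$, with $v$ and $\tau v$ not both special for that type.
\end{lemma}

\begin{proof}
Suppose not, and take $L=100^5$. Cut the path into $100$ equal blocks. If some block omits a type that occurs in the path, pass to that block and repeat. We obtain $100$ consecutive blocks that all use the same set $J$ of types. Discard the first block. Every region with type in $J$ that the remaining path meets was then entered by the original path.

At each vertex $g$, put $d_i=(\tau-1)g\omega_i$. By \eqref{eq:rec}, an edge of type $i$ replaces $d_i$ by $-d_i+2d_{i+2}+2d_{i-2}$ and leaves the other $d_j$ unchanged. Our supposition has two consequences.
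\begin{enumerate}[(a)]
\item If $i\in J\cap\{1,3,4\}$ then $d_i$ vanishes identically, so $d_{i+2}+d_{i-2}=0$ at every edge of type $i$.
\item If $i\in J\cap\{2,5\}$ then, by \eqref{eq:chord}, $d_i$ cannot take the same non-zero value on two different regions.
\end{enumerate}
In particular $d_1$, $d_3$ and $d_4$ are constant. We show that $\tau$ fixes four linearly independent vectors. It is then the identity or a reflection, which is a contradiction.

Suppose first that $3\in J$; the case $4\in J$ is symmetric. Then $d_3=0$, and $d_5=-d_1$ at each edge of type $3$. If $1\in J$ then $d_1=0$ and $d_4=-d_3=0$, so four of the $d_i$ vanish at such an edge.

If $1\notin J$ then $5\in J$, because the path is reduced. Choose vertices $g$ and $gw$ on two edges of type $3$ that are separated by an edge of type $5$. By (b), $d_5=d_1=0$ at both. If $4\in J$ then $d_4=0$ as well, and we are done. Otherwise $w\in\langle s_2,s_3,s_5\rangle$ and
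\[
w\omega_5=\omega_5-x\alpha_5-y\alpha_2-z\alpha_3
\]
for bounded integers $x,y,z$. Here $x>0$, since $\omega_5-w\omega_5$ is twice a non-empty sum of positive roots, each congruent to $\alpha_5$ modulo $2$. The products of $w\omega_5$ with $\alpha_4$ and $\alpha_2$ are $y$ and $x-y$, which do not both vanish modulo $p$. So the fixed vectors $g\omega_1$, $g\omega_3$, $g\omega_5$ and $gw\omega_5$ are independent.

If neither $3$ nor $4$ is in $J$ then, as the path is reduced, it alternates between types $2$ and $5$. The values of $d_2$ on successive regions are given by a polynomial of degree at most two, and so are those of $d_5$. If neither polynomial is zero, then all four regions of some corner are moved by $\tau$, and so are special. This contradicts transversality. So suppose, by symmetry, that $d_5=0$ throughout. The rule for edges of type $5$ gives $d_2=-d_3$, which is constant and hence zero by (b). Thus $d_2=d_3=d_5=0$, and the rule for edges of type $2$ gives $d_4=0$.
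\end{proof}

\subsection{Random colourings}

Let $U=x_1\cdots x_p$ be a binary word of length $p$. A \emph{$U$-colouring} of $\Sigma$ gives each region a colour of the same type and parity, as follows. Ordinary regions get ordinary colours, and special $5$-regions get $c_0$ or $c_1$. The special $2$-regions are indexed by $j\in\Z/2p$, where region $j$ has vector $v_j$ and the parity of $j$. Region $2i$ gets the colour $a$, and region $2i-1$ gets $a_{x_i}$.

A colouring defines a combinatorial map $\Sigma\to B$, because an edge of type $i$ changes the $i$th parity and no region of any other type. Reduced paths lift to geodesics in $X$, compatibly with shuffling, and transverse paths lift to transverse geodesics. Every wall contains a vertex with trivial matrix and even second parity. Starting there or at its neighbour of type $1$, the two cycles of the wall map to loops of the form $U^b$.

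\begin{lemma}\label{lem:colour}
For every $0<\theta<1$ there is $q$ with the following property. Fix $m$, let $p$ be a sufficiently large prime, and put $k=\lceil\theta\ell\rceil$. Given binary words $U_1,\ldots,U_m$ of length $p$, there are $U_t$-colourings of disjoint copies $\Sigma_t$ of $\Sigma$ such that the following holds. Suppose that two paths in $\coprod_t\Sigma_t$ have the same label, of length $k$, and start at vertices with the same parities. If the first is transverse, and the regions that they enter have the same colours in order, then the paths are equal.
\end{lemma}

\begin{proof}
Colour the ordinary regions independently and uniformly. Fix two distinct paths with the same label and initial parities, the first transverse, and cut them into $n=\lfloor k/L\rfloor$ segments of length $L$. We claim that in each segment they enter, at the same step, two distinct regions that are not both special.

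If the paths lie in the same $\Sigma_t$, they differ by an element of $A$ with trivial parities. Its matrix is a non-trivial element of $SO(V/pV)$, and the claim is Lemma \ref{lem:window}. If they lie in different copies, it suffices to note that a transverse path of length $L$ enters an ordinary region.

If one of the resulting $n$ pairs contains a special region, its two colours differ. Otherwise, by Lemma \ref{lem:girth}(i), each region occurs in at most two of the pairs, and at least $n/2$ of the corresponding equalities of colours are independent. So the colours agree with probability at most $q^{-n/2}$.

There are at most $(32mp^{25})^25^k$ pairs of paths to consider, and $k\sim\frac12\theta\log p$. For $q$ large in terms of $\theta$ and $L$, the union bound tends to zero.
\end{proof}

We now fix
\[
\theta=\epsilon/(10\Lambda^3)\,,
\]
with $\epsilon$ and $\Lambda$ as in Proposition \ref{prop:sc}, and we let $q$ be given by Lemma \ref{lem:colour}. This determines the group $M$ once and for all.

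\section{Making relators central}\label{sec:tubes}

This section proves our main technical result.

\begin{proposition}\label{prop:tubes}
Let $\phi_0:M\to\Gamma_0$ be a spanning map. Let $\pi:\Gamma_0\to\Gamma$ be an epimorphism to a torsion-free hyperbolic group such that $\phi=\pi\phi_0$ is $\Lambda^3$-faithful. Let $\psi:M\to\Gamma$ be $\Lambda$-faithful and independent of $\phi$, and let $F\subseteq\Gamma\smallsetminus1$ be a finite set of elements that are independent of $\psi$. Then $\Gamma$ has a torsion-free hyperbolic quotient $\bar\Gamma$ such that:
\begin{enumerate}[(i)]
\item $[\ker\pi,\Gamma_0]\subseteq[P,P]$, where $P=\ker(\Gamma_0\to\bar\Gamma)$;
\item the quotient map preserves every element of $F$;
\item in $\bar\Gamma$, the map $\psi$ is $\Lambda^2$-faithful and independent of every element of $F$.
\end{enumerate}
\end{proposition}

Write $\lambda=\Lambda^3$, and let $s$ be the constant in (F1) for $\phi$. Below, $p$ is a large prime, and $O(1)$ denotes a bound that is independent of $p$ and of the colourings.

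\subsection{Tubes}

Since $\Gamma$ is finitely presented, $\ker\pi$ is the normal closure of a finite set. Let $t$ run over the pairs $(u,x)$ in which $u$ belongs to this set and $x$ belongs to a finite generating set of $\Gamma_0$.

Write $u$ as a product of elements $x_w$, and concatenate the corresponding words $w$. Pad the result with the two words of coprime lengths for which $x_w=1$, to obtain a binary word $U_t$ of length exactly $p$. For every $b\in\mathcal B$, the loop $U_t^b$ represents $u$ in $\Gamma_0$, and so is trivial in $\Gamma$. Its initial segments take only $O(1)$ values in $\Gamma$. Colour the surfaces $\Sigma_t$ as in Lemma \ref{lem:colour}.

The wall through the identity vertex of $\Sigma_t$ is the $1$-skeleton of an annulus of squares. Remove the interior of this annulus, leaving two boundary cycles $C^+$ and $C^-$, where $C^+$ contains the identity. Then attach an arc $e$ in place of the edge of type $1$ at the identity. Call the resulting connected complex $Y_t$.

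Map $Y_t$ to $B$ using the colouring, so that $C^+$ maps to some $U_t^b$. Send $e$ to a loop $\xi$ of length $O(1)$ with $\phi_0(\eta_b\xi\eta_b^{-1})=x$, followed by the image of the edge that $e$ replaces. Using the path $\eta_b$, let $K_t^0$ be the image of $\pi_1Y_t$ in $\Gamma_0$, and let $K_t=\pi(K_t^0)$.

Because $\Sigma_t$ is orientable, the loop $C^+e(C^-)^{-1}e^{-1}$ is null-homologous in $Y_t$. Its image in $\Gamma_0$ is $uxu^{-1}x^{-1}$, so
\begin{equation}\label{eq:comm}
uxu^{-1}x^{-1}\in[K_t^0,K_t^0]\,.
\end{equation}
It remains to show that the subgroups $K_t$ satisfy the small-cancellation condition.

\subsection{Shortest paths}

Let $\univ Y_t$ be the covering space of $Y_t$ with deck group $K_t$. It maps equivariantly to the quotient of $X$ by $\ker\phi$, on which $\Gamma$ acts freely. We write $\iota$ for the resulting map from its vertices to the model $Z$ of $\Gamma$.

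A \emph{hub} of $Y_t$ is one of the remaining walls, or the graph $C^+\cup e\cup C^-$. Every loop in a hub is trivial in $\Gamma$, because the long cycles read $U_t^b$. So each hub lifts isomorphically to $\univ Y_t$. We also call the lifts hubs. Their images in $Z$ have diameter $O(1)$.

Metrise the $1$-skeleton of $\univ Y_t$ by giving the edges of hubs length $0$ and all other edges length $1$. A shortest path breaks up into \emph{legs}, which are joined to each other inside hubs and meet hubs only at their endpoints. Call a path \emph{clear} if it is reduced and none of its shuffles contains an edge of a hub.

\begin{lemma}\label{lem:legs}
Legs are clear, and clear paths are transverse. A leg joining two hubs has length greater than $\ell$. Each non-trivial element of $K_t$ moves every vertex by more than $\ell$.
\end{lemma}

\begin{proof}
Every edge of a removed square belongs to a wall. So two consecutive edges of commuting types, neither in a hub, span a square of $\univ Y_t$ and can be shuffled. If repeated shuffling of a leg produced a cancellation or an edge of a hub, the path would not be shortest. So legs are clear. The next two assertions follow from Lemma \ref{lem:girth}(iii) and (ii).

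In particular, distinct hubs are at distance greater than $\ell$. Suppose that $g\in K_t$ moves a vertex by at most $\ell$, and consider a shortest path realising this. If it meets no hub then it projects to a closed reduced path in $\Sigma_t$, so $g=1$ by Lemma \ref{lem:girth}(i). If it meets a hub, then $g$ moves that hub by at most $\ell$, and so stabilises it. Again $g=1$, since hubs lift isomorphically.
\end{proof}

\begin{lemma}\label{lem:match}
For every $r$ there is a constant $C$, independent of $p$, with the following property. Let $\sigma$ and $\sigma'$ be clear paths in $\univ Y_t$ and $\univ Y_{t'}$, with $|\sigma|\geq k+C$. Suppose that $\iota\sigma$ is $r$-parallel to $\gamma\iota\sigma'$ for some $\gamma\in\Gamma$. Then $t=t'$, $\gamma\in K_t$, and some shuffles of $\sigma$ and $\gamma\sigma'$ pass within one edge of each other.
\end{lemma}

\begin{proof}
By (F2), the images of $\sigma$ and $\gamma\sigma'$ in $\ker\phi\backslash X$ have $O(1)$-parallel lifts to $X$. By Lemma \ref{lem:factor}, after shuffling, these lifts contain subpaths with a common label $c$ of length at least $k$. Let $z,z'\in X$ be their initial vertices, and let $y,y'$ be the corresponding vertices of $\univ Y_t$ and $\univ Y_{t'}$.

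Either $z=z'$, or they are joined by an edge of some type $i$ that commutes with all the types in $c$. In the latter case, if the $i$th parities of $y$ and $y'$ differ, let $y''$ be the neighbour of $y'$ of type $i$. This edge was not removed, since otherwise the subpath starting at $y'$ would lie in a hub. In all other cases put $y''=y'$.

Now $y$ and $y''$ have the same parities, and the paths in $\Sigma_t$ and $\Sigma_{t'}$ that start at their images and follow the types of $c$ enter regions of the same colours. By Lemma \ref{lem:colour}, $t=t'$ and $y=gy''$ for some $g\in K_t$.

The vertex of $X$ that corresponds to $y''$ differs from $z$ by at most one edge, and has the same colours as $z$. So it equals $z$. Hence $\gamma y''$ and $gy''$ have the same image in $\ker\phi\backslash X$, and $\gamma=g$.
\end{proof}

\subsection{The small-cancellation condition}

\begin{proof}[Proof of Proposition \ref{prop:tubes}]
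Consider a shortest path in $\univ Y_t$. By (F1), its legs map to uniform quasigeodesics in $Z$, joined by jumps of size $O(1)$.

At each hub, the images of the two adjacent legs backtrack by at most $sk+O(1)$. Indeed, otherwise these legs would contain subpaths, at least ten edges away from the hub, to which Lemma \ref{lem:match} applies with $\gamma=1$. The resulting shuffles would give a shortcut avoiding the hub.

Each interior leg has endpoints at distance at least $s\ell/\lambda-O(1)$ in $Z$, and $k\sim\theta\ell<\ell/(10\lambda)$. So the standard estimate for broken geodesics applies. The geodesic of $Z$ joining the ends of the path is a concatenation of \emph{pieces}, each $O(1)$-parallel to the image of a subpath of a leg. Each piece is shorter than the distance spanned by its leg by at most $2sk+O(1)$. In particular, all pieces except the first and last have length at least $8sk-O(1)$.

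Let $H_t$ be the hull of $\iota(\univ Y_t)$. It lies in the $O(1)$-neighbourhood of $\iota(\univ Y_t)$, so $K_t$ acts cocompactly on it. We discard any $K_t$ that is trivial, and estimate $T$ and $\Delta$ for the rest.

A shortest path of length $n\geq\ell$ crosses at most $2n/\ell$ hubs. So its endpoints map to points at distance at least
\[
\frac{sn}{\lambda}-\frac{2n}{\ell}\bigl(2sk+O(1)\bigr)\geq\frac{sn}{2\lambda}\,.
\]
The axis of a non-trivial element of $K_t$ lies $O(1)$-close to $\iota(\univ Y_t)$. Therefore, by Lemma \ref{lem:legs},
\[
T\geq s\ell/(2\lambda)-O(1)\,.
\]

Suppose that $H_t$ and $\gamma H_{t'}$ overlap by more than $4sk+C'$, for a large constant $C'$. Then there is a geodesic of about that length lying $O(1)$-close to a concatenation of pieces from each. Halving it twice, we find a subsegment of length $sk+C'/4-O(1)$ that runs along a single piece from each. By (F1) and Lemma \ref{lem:match}, $t=t'$ and $\gamma\in K_t$. Hence
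\[
\Delta\leq4sk+O(1)\,.
\]

Thus $T\to\infty$ and $\limsup\Delta/T\leq8\lambda\theta<\epsilon$ as $p\to\infty$. For large $p$, Proposition \ref{prop:sc} applies to the quotient $\bar\Gamma$ of $\Gamma$ by the $K_t$.

Since $\psi$ is independent of $\phi$, it has bounded overlaps with pieces, and hence with the translates of the $H_t$. So $\psi$ is admissible. Together with Lemma \ref{lem:short}, this gives (ii) and (iii).

Finally, $K_t^0\subseteq P$ for all $t$. By \eqref{eq:comm}, the normal generators of $\ker\pi$ are central in $\Gamma_0/[P,P]$, which is (i).
\end{proof}

\section{Monsters}\label{sec:monsters}

We now alternate Propositions \ref{prop:install} and \ref{prop:tubes}.

\begin{proof}[Proof of Theorem \ref{thm:B}]
We use the same names for elements of $\Gamma$ and for their images in quotients. Enumerate $\Gamma\times\Gamma$. Exhaust $\Gamma$ by finite sets $F_0\subseteq F_1\subseteq\cdots$, where $F_0$ contains $SS^{-1}$ and a non-trivial commutator. We construct epimorphisms of torsion-free hyperbolic groups
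\[
\Gamma=\Gamma_0'\to\Gamma_1\to\Gamma_1'\to\Gamma_2\to\Gamma_2'\to\cdots
\]
together with pairs $(f_i,h_i)$ that do not commute in $\Gamma_i'$. For $i\geq1$ we also construct a spanning map $\phi_i:M\to\Gamma_i$ whose composition with $\Gamma_i\to\Gamma_i'$ is $\Lambda^2$-faithful and independent of $f_i$.

Let $(f_0,h_0)$ be any non-commuting pair. Given stage $i$, let $(f_{i+1},h_{i+1})$ be the first pair not yet chosen that does not commute in $\Gamma_i'$. Let $F$ consist of those elements of $F_i\cup\{f_{i+1},[f_{i+1},h_{i+1}]\}$ that are non-trivial in $\Gamma'_i$.

Apply Proposition \ref{prop:install} to $\Gamma_i'$, the pair $(f_i,h_i)$, the set $F$ and, if $i\geq1$, the map $\phi_i$. This produces $\Gamma_{i+1}$ and $\phi_{i+1}$. If $i=0$, put $\Gamma_1'=\Gamma_1$. Otherwise, $\phi_i$ is $\Lambda^3$-faithful in $\Gamma_{i+1}$ and independent of $\phi_{i+1}$. Apply Proposition \ref{prop:tubes} to $\Gamma_i\to\Gamma_{i+1}$, with $\phi_0=\phi_i$ and $\psi=\phi_{i+1}$, to obtain $\Gamma'_{i+1}$. This completes the induction.

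Let $G$ be the direct limit. It is torsion-free and non-abelian, and $S$ embeds in it. A pair that does not commute in $G$ is eventually chosen, and so generates $G$. Hence every proper subgroup is abelian. Each $g\neq1$ in $G$ is preserved at all sufficiently late stages, so its centraliser in $G$ is the image of a cyclic group. Therefore every proper subgroup is cyclic.

A non-trivial, proper normal subgroup would be infinite cyclic, with a cyclic centraliser of index at most two. Then $G$ would be torsion-free and virtually cyclic, hence abelian. So $G$ is simple, which proves (i).

In particular $G$ is perfect, so some $\Gamma_j$ with $j\geq1$ is perfect. Let $P=\ker(\Gamma_j\to G)$, and consider the $\Z G$-module $R=P/[P,P]$. For $i\geq j$, let $R_i$ be the image of $\ker(\Gamma_j\to\Gamma_i)$ in $R$. Then $R_j=0$ and $R=\bigcup_iR_i$. By Proposition \ref{prop:tubes}(i), $G$ acts trivially on $R_{i+1}/R_i$.

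Suppose that $G$ acts trivially on $R_i$. For $r\in R_{i+1}$, the map $g\mapsto gr-r$ is then a homomorphism from $G$ to the abelian group $R_i$, and so vanishes. By induction, $G$ acts trivially on $R$. The five-term exact sequence now reads
\[
H_2(G;\Z)\to R\to H_1(\Gamma_j;\Z)=0\,.
\]
Homology commutes with direct limits, so $H_2(G;\Z)=0$ by Proposition \ref{prop:install}(i). Therefore $R=0$, and $P$ is perfect. This proves (ii).
\end{proof}

\section{Questions}\label{sec:questions}

The surfaces of Section \ref{sec:tubes} make relators redundant, but they introduce many relations among relators, and we have no control over these. Strebel's theorem concerns groups of type $FP$, so the following case is of particular interest.

\begin{question}
Is there a torsion-free Tarski monster of type $FP$? Can it have cohomological dimension two?
\end{question}

Our surfaces have fundamental groups with arbitrarily long generators, and it is not clear how to combine them with relators of a fixed exponent.

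\begin{question}
Is there an infinite group of type $FP_2$ in which every non-trivial proper subgroup is cyclic of the same prime order?
\end{question}

Finally, we have not tried to limit the size of the homological fillings that the construction produces.

\begin{question}
Can a Tarski monster of type $FP_2$ have polynomial homological Dehn function?
\end{question}

\end{document}
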